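# Torsors under algebraic tori in the Grothendieck ring of varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare two torsors under an algebraic torus whose cohomology classes generate the same subgroup. For an arbitrary torus, we show that they become piecewise isomorphic after multiplication by a quasi-trivial torus. If their order $n$ is invertible in the base field, we show that the difference of their classes in the Grothendieck ring of varieties is killed by a power of $n$.

As an application, we prove that the norm hypersurfaces $N_{E/k}(x)=c$ and $N_{E/k}(x)=c^r$ have the same class whenever $[E:k]$ is prime to $r$ and to the characteristic. We also determine when two products of Severi–Brauer varieties in characteristic zero have the same class.

## 1. Introduction

**1.1 Context.** In [Ami55], S. A. Amitsur conjectures that two Severi–Brauer varieties of the same dimension are birational if their classes generate the same subgroup of the Brauer group. He proves this for cyclic algebras. Further cases are due to P. Roquette [Roq64], S. Tregub [Tre91] and D. Krashen [Kra03], and J. Kollár [Kol25] treats the case where the index is not a prime power.

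One may ask instead for an equality in the Grothendieck ring $K_0(\mathrm{Var}_k)$. Products of conics and of Severi–Brauer surfaces are studied from this point of view by Kollár [Kol05] and A. Hogadi [Hog09]. Recently H.-Y. Lin, P. Sechin and E. Shinder conjectured the equality for Severi–Brauer varieties of every dimension [LSS26, Conjecture 1.1], and proved its counterpart for integral Chow motives.

A Severi–Brauer variety compactifies a torsor under a particular rational torus. In this paper we consider all tori. Do two torsors that generate the same subgroup of $H^1(k,T)$ have the same class in $K_0(\mathrm{Var}_k)$?

Each of the two torsors is a quotient of the other by a finite subgroup of $T$. This does not answer the question: by the examples of R. Swan [Swa69], isogenous tori need not even be stably birational. Moreover, a general torus is not rational, its torsors are not described by Brauer classes, and its only automorphisms may be $\pm1$.

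We give a positive answer up to torsion for every torus, and an exact positive answer for the norm-one tori and their duals. We do not decide whether the torsion difference vanishes for all tori, and we prove nothing new about the birational conjecture.

**1.2 Set-up.** A variety over a field $k$ is a separated $k$-scheme of finite type, and $\mathbb L=[\mathbb A^1]$. We write $Z\approx Z'$ if $Z$ and $Z'$ are *piecewise isomorphic*, that is, if they have finite partitions into locally closed subvarieties which can be matched by isomorphisms. The group $K_0(\mathrm{Var}_k)$ is the group completion of the monoid of varieties modulo $\approx$.

For a torus $T$ and $y\in H^1(k,T)$, we denote the corresponding torsor by $T_y$. Thus $T_{ry}\simeq T_y/T[r]$ for $r\neq0$. A torus is *quasi-trivial* if it is the Weil restriction $\mathrm{Res}_{E/k}\mathbb G_m$ for an étale algebra $E$.

**1.3 Outline of the paper and main results.** In Section 2 we move a finite subgroup from $T$ into an auxiliary torus, where dividing by it has no effect. In Section 3 we construct enough auxiliary tori by means of induction theorems for rational characters. In Section 4 we cancel them, after passing to a maximal algebraic extension over which a given class survives. This gives our main result.

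**Theorem A.** *Let $T$ be a torus over a field $k$, and let $y,y'\in H^1(k,T)$ generate the same subgroup, of order $n$.*

1. *There is a quasi-trivial torus $Q$ such that $T_y\times Q\approx T_{y'}\times Q$.*
2. *If $n$ is invertible in $k$, then $[T_y]-[T_{y'}]\in K_0(\mathrm{Var}_k)$ is killed by a power of $n$.*

In Section 5 we remove the torsion for norm-one tori, with no assumption on the Galois group.

**Theorem B.** *Let $E$ be an étale $k$-algebra. Let $c,c'\in k^*$ generate the same subgroup of $k^*/N_{E/k}(E^*)$, of order invertible in $k$. Then the hypersurfaces $N_{E/k}(x)=c$ and $N_{E/k}(x)=c'$ have the same class in $K_0(\mathrm{Var}_k)$.*

The proof goes through the dual tori, and hence through Severi–Brauer varieties. In Section 6 we deduce a statement for products in all dimensions.

**Theorem C.** *Let $X_1,\dots,X_s$ and $X'_1,\dots,X'_s$ be Severi–Brauer varieties with $\dim X_i=\dim X_i'$. Assume that both families generate the same subgroup of $\mathrm{Br}(k)$, of order invertible in $k$. Then $[X_1\times\dots\times X_s]=[X'_1\times\dots\times X'_s]$.*

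For $s=1$ this is the equality predicted in [LSS26], under our restriction on the characteristic.

**1.4 Notation.** We set $\langle d\rangle_x=1+x+\dots+x^{d-1}$ and $\langle d\rangle=\langle d\rangle_{\mathbb L}$.

For a finite separable extension $K/k$ and a non-zero étale $K$-algebra $K'$, we set
$$T(K'/K)=\mathrm{Res}_{K'/k}\mathbb G_m\,/\,\mathrm{Res}_{K/k}\mathbb G_m .$$
By Hilbert's Theorem 90, for every field extension $l/k$,
$$H^1(l,T(K'/K))=\ker\big(\mathrm{Br}(K\otimes l)\to \mathrm{Br}(K'\otimes l)\big). \tag{1}$$
This group is killed by $[K':K]$.

Let $F/k$ be a finite Galois extension with group $G$. Tori split by $F$ correspond to $G$-lattices by taking characters, and subtori correspond to quotient lattices. We denote by $\chi(T)$ the class of the lattice of $T$ in the Grothendieck group $R(G)$ of $\mathbb Q[G]$-modules. It determines $T$ up to isogeny. For subgroups $H'\subset H$, the lattice of $T(F^{H'}/F^H)$ is
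$$I(H/H')=\ker\big(\mathbb Z[G/H']\to\mathbb Z[G/H]\big).$$

The lattice $I(\langle g\rangle/1)=\mathbb Z[G](g-1)$ has one generator, subject only to being killed by the *norm* of $g$, the sum of the elements of $\langle g\rangle$. Let $N$ be generated by a conjugation-invariant subset $\Sigma\subset G$. Then, for every lattice $M$,
$$I_NM:=\sum_{g\in N}(g-1)M\ \text{ is a quotient of a sum of lattices } I(\langle g\rangle/1),\ g\in\Sigma. \tag{2}$$
We write $M_N=M/I_NM$ and $M_{(p)}=M\otimes\mathbb Z_{(p)}$.

## 2. Quotients of torsors by finite subgroups

In this section we reduce the comparison of two torsors to a decomposition of $\chi(T)$.

**2.1 Fibrewise arguments.** The following standard lemma is proved by spreading out and Noetherian induction; see [NS11].

**Lemma 2.1.** *Let $Z\to B$ and $Z'\to B$ be morphisms of varieties, and let $c\in\mathbb Z[\mathbb L]$.*

1. *If $Z_b\approx Z'_b$ over the residue field of every point $b\in B$, then $Z\approx Z'$.*
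2. *If $[Z_b]=c[Z'_b]$ for every $b\in B$, then $[Z]=c[Z']$.*

For instance, Hilbert's Theorem 90 gives
$$T(K'/K)\times \mathrm{Res}_{K/k}\mathbb G_m\approx \mathrm{Res}_{K'/k}\mathbb G_m. \tag{3}$$

**2.2 Moving a finite subgroup.** The next lemma is a version for torsors of the exchange argument for lattices in a genus, which goes back to Roiter [CR81, §31].

**Lemma 2.2.** *Let $A$ and $B$ be tori split by $F$, and let $r$ be prime to $|G|$ and invertible in $k$. Let $\Gamma$ be a group scheme embedded in both $A[r]$ and $B[r]$. Then, for every $A$-torsor $Y$,*
$$(Y/\Gamma)\times B\simeq Y\times(B/\Gamma).$$

*Proof.* We first extend the identity of $\Gamma$ to a homomorphism $f:B\to A$. On characters, this means lifting $\hat A\to\hat\Gamma$ equivariantly along the surjection $\hat B\to\hat\Gamma$. The obstruction lies in a group $H^1(G,-)$ and is killed by $r$, so it vanishes.

Likewise, the identity of $\Gamma$ extends to $g:A\to B$. We multiply $g$ by a multiple of $|G|$ that is congruent to $1$ modulo $r$. Then $g_*Y$ is trivial, so there is a $g$-equivariant morphism $\gamma:Y\to B$.

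Consider the automorphisms
$$(x,b)\mapsto(f(b)^{-1}x,\,b)\qquad\text{and}\qquad(x,b)\mapsto(x,\,b\,\gamma(x)^{-1})$$
of $Y\times B$. They transform the diagonal action of $\Gamma$ into its action on the second factor and on the first factor, respectively. Hence both sides are isomorphic to the quotient by the diagonal action. ∎

**2.3 Rigid tori and neutral pairs.** Fix a prime $p$. Set $p^*=p$ if $p$ is odd and $p^*=4$ if $p=2$, and let
$$\Omega_p=\mu_{p-1}\times(1+p^*\mathbb Z_p)\subset\mathbb Z_p^*.$$
An element $\rho\in\Omega_p$ acts on a torsion abelian group by multiplication on the $p$-primary part and trivially on the other primary parts.

Let $y$ and $y'$ generate the same subgroup, of order $n$. Then $y'$ or $-y'$ is obtained from $y$ by applying one element of $\Omega_p$ for each prime $p\mid n$. Since $T_{y'}\simeq T_{-y'}$, it is always enough to compare $T_y$ with $T_{\rho y}$.

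We *represent* $\rho$ by a positive integer $r$ that is $p$-adically close to $\rho$ and congruent to $1$ modulo a sufficiently divisible integer prime to $p$. Each argument involves finitely many tori and isogenies. We may therefore assume that $r$ is invertible in $k$, is prime to $|G|$ and to the degrees of these isogenies, and acts as $\rho$ on every group killed by $|G|$.

**Definition 2.3.** Let $\Omega$ be $\Omega_p$ or one of its two factors.

- A torus $U$ is *rigid* for $\Omega$ if $U_u\approx U_{\rho u}$ for every field extension $l/k$, every $u\in H^1(l,U)$ and every $\rho\in\Omega$.
- A pair of tori $U\subset S$ is *neutral* for $\Omega$ if $S/U[r]\approx S$ for the representatives $r$ of every $\rho\in\Omega$.

Replacing $\approx$ by equality of classes, we obtain *weakly rigid* tori and *weakly neutral* pairs.

Products of neutral pairs are neutral, and similarly in the weak case.

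**Lemma 2.4.**

1. *If $U\subset T$ is rigid and $Y$ is a $T$-torsor, then $Y/U[r]\approx Y$. In particular, $U\subset T$ is neutral, and an almost direct product of rigid subtori is rigid. The weak versions also hold.*
2. *If some homomorphism $s:S\to U$ restricts on $U\subset S$ to multiplication by an integer $m$ prime to $p$, then $U\subset S$ is neutral.*

*Proof.* Over a point of $Y/U$, the fibres of $Y$ and $Y/U[r]$ are of the form $U_u$ and $U_{\rho u}$, so Lemma 2.1 applies. For an almost direct product of subtori $U_i$, we divide by the groups $U_i[r]$ one at a time.

For (2), we may assume that $r\equiv1\bmod m$. The endomorphism $\mathrm{id}+\frac{r-1}{m}s$ of $S$ induces $r$ on $U$ and the identity on $S/U$. It therefore identifies $S/U[r]$ with $S$. ∎

**Proposition 2.5.** *Let $T_0\subset T$ be rigid, and let $U_1\subset S_1$ and $U_2\subset S_2$ be neutral. Assume that*
$$e\,\chi(T/T_0)=\chi(U_2)-\chi(U_1)$$
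*for some $e\ge1$. Then, for all $y\in H^1(k,T)$ and $\rho\in\Omega$,*
$$T_{\rho^ey}\times S_1\times S_2\approx T_y\times S_1\times S_2 .$$
*Under the weak hypotheses, the two sides have the same class.*

*Proof.* Choose a subtorus $T'$ such that $T'\times T_0\to T$ is an isogeny, and set $Y_i=T_y/T'[r^i]$. Lemma 2.4(1), applied $e$ times, gives $T_{\rho^ey}\approx Y_e$.

The torus $U_2$ is isogenous to $U_1\times T'^e$. Hence $U_2[r]=\Gamma_0\times\Gamma_1\times\dots\times\Gamma_e$, with $\Gamma_0\simeq U_1[r]$ and $\Gamma_i\simeq T'[r]$ for $i\geq1$. Set $B_i=S_2/(\Gamma_{i+1}\cdots\Gamma_e)$.

Since $T'[r^i]/T'[r^{i-1}]\simeq\Gamma_i$, Lemma 2.2 gives $Y_i\times B_i\simeq Y_{i-1}\times B_{i-1}$. Thus $Y_e\times S_2\simeq T_y\times B_0$. The same lemma gives $(S_1/\Gamma_0)\times B_0\simeq S_1\times(B_0/\Gamma_0)$. Therefore
$$Y_e\times(S_1/U_1[r])\times S_2\simeq T_y\times S_1\times(S_2/U_2[r]),$$
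and we conclude by neutrality. ∎

**Example 2.6.** The pair $S\subset S$ is always neutral. So $T_{\rho y}\times S\approx T_y\times S$ for every torus $S$ isogenous to $T$.

## 3. Decomposition of a rational character

We now produce the neutral pairs. Keep $F$, $G$ and $p$, and let $N\subset G$ be the subgroup generated by the elements of $p$-power order. We call a torus *elementary* if its lattice is a sum of lattices $I(Z/Z')$, where $Z$ is a cyclic $p$-subgroup of $G$.

**Proposition 3.1.** *Let $\Omega$ be $\mu_{p-1}$ or $1+p^*\mathbb Z_p$, and let $\chi\in R(G)$. There are an integer $e\geq 1$, such that $\rho\mapsto\rho^e$ is bijective on $\Omega$, and neutral pairs $U_i\subset S_i$ with*
$$e\chi=\chi(U_2)-\chi(U_1).$$
*Each $S_i$ is the product of an elementary torus and a quasi-trivial torus. If $\chi^N=0$, the $S_i$ can be chosen elementary.*

The rest of this section is the proof. Let $\Lambda\subset R(G)$ be generated by the $\chi(U)$ such that $U\subset S$ is neutral for some elementary $S$. Every element of $\Lambda$ has zero $N$-invariants. Let $\Pi\subset R(G)$ be generated by the projective $\mathbb Z_{(p)}[G]$-modules.

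**3.1 Exponents.** The *$p$-exponent* of a lattice $M$, with torus $U$, is the least power of $p$ that kills the $p$-primary part of $H^1(l,U)$ for all $l/k$. It does not increase under induction from a subgroup, by Shapiro's lemma. Nor does it increase on passing to a direct summand of $M_{(p)}$.

In particular, if $M_{(p)}$ is projective, then $M$ has $p$-exponent $1$, and $U$ is rigid.

**Lemma 3.2.**

1. *If $M$ has $p$-exponent $1$ and $(M_{(p)})_N=0$, then the class of $M$ lies in $\Lambda$.*
2. *An element of $\Pi$ with zero $N$-invariants lies in $\Lambda$.*

*Proof.* In (1), the sublattice $I_NM$ has finite index prime to $p$, so its torus is rigid. This torus embeds in an elementary torus by (2) of §1.4.

For the second statement, write the element as $P_1-P_2$ with $P_1,P_2$ projective. The lattices $(P_i)_N$ over $\mathbb Z_{(p)}[G/N]$ have the same character. Since $p\nmid|G/N|$, they are isomorphic. Lift an isomorphism to $f:P_1\to P_2$, and let $D$ be the cokernel of $f$. Then $D_N=0$.

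Let $N_0$ be generated by the elements $h\in N$ of order prime to $p$. As $N/N_0$ is a $p$-group, Nakayama's lemma gives $D_{N_0}=0$. So $D$ is a quotient of a sum $P_0$ of modules $\mathbb Z_{(p)}[G](h-1)$. These modules are projective and have zero $N$-coinvariants.

We obtain a surjection $P_1\oplus P_0\to P_2$. Its kernel $P_3$ is projective and satisfies $(P_3)_N=0$. Thus $P_1-P_2=P_3-P_0$, which lies in $\Lambda$ by the first statement. ∎

**3.2 Induction.** For a prime $q$, a group is *$q$-hyperelementary* if it is a semidirect product $C\rtimes P$, with $C$ cyclic of order prime to $q$ and $P$ a $q$-group. We use two classical results.

- The rational representations induced from $q$-hyperelementary subgroups generate a subgroup of $R(G)$ of finite index prime to $q$ (Witt–Berman, [Ser77, §12.6]).
- Let $P_0$ be a normal subgroup of a finite $p$-group $P$. If $P_0$ contains no subgroup $(\mathbb Z/p)^2$ that is normal in $P$, then $P_0$ is cyclic, or $p=2$ and $P_0$ is dihedral, semidihedral or generalised quaternion [Ber08, Lemma 1.4].

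**Lemma 3.3.** *The index of $\Lambda+\Pi$ in $R(G)$ is a power of $p$.*

*Proof.* Apply the Witt–Berman theorem for all $q\ne p$. It is then enough to show that $\mathrm{Ind}_H^G\psi\in\Lambda+\Pi$ when $\psi$ is irreducible and $H$ has a normal cyclic Sylow $p$-subgroup $Z$.

Suppose first that $Z$ acts non-trivially on $\psi$, with kernel $Z'$, and let $M\subset\psi$ be an $H$-lattice. The subgroups of $Z$ are normal in $H$. So $\mathbb Z[Z]$ acts through $\mathbb Z[\zeta]$, where $\zeta$ is a root of unity of order $|Z/Z'|$. The module $M_{(p)}$ is free over the discrete valuation ring $\mathbb Z_{(p)}[\zeta]$. It is also a summand of $\mathrm{Ind}_Z^HM_{(p)}$, because $p\nmid[H:Z]$.

Now $\mathrm{Ind}_Z^G\mathbb Z[\zeta]\simeq I(Z''/Z')$, where $Z''/Z'$ is the subgroup of order $p$ of $Z/Z'$. Hence $\mathrm{Ind}_H^GM_{(p)}$ is a summand of $I(Z''/Z')^t_{(p)}$ for some $t$. The image of $I(Z''/Z')^t$ in this summand defines a subtorus satisfying Lemma 2.4(2). Thus $\mathrm{Ind}_H^G\psi\in\Lambda$.

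Suppose now that $Z$ acts trivially, and let $H'$ be a complement of $Z$ in $H$. Then $\mathrm{Ind}_{H'}^H\psi$ is the sum of $\psi$ and of representations of the first kind. Since $\mathrm{Ind}_{H'}^G\psi\in\Pi$, we are done. ∎

**Lemma 3.4.** *If $\Omega=1+p^*\mathbb Z_p$, then the index of $\Lambda+\Pi$ in $R(G)$ is prime to $p$.*

*Proof.* For this $\Omega$, every torus whose $p$-exponent divides $p^*$ is rigid. We therefore have the following criterion.

$(\ast)$ *If the $p$-exponent of a lattice divides $p^*$, and if each member of some generating set is killed by the norm of an element of $p$-power order, then the class of the lattice lies in $\Lambda$.*

By the Witt–Berman theorem, it is enough to treat $\mathrm{Ind}_H^G\psi$, where $H=C\rtimes P$ is $p$-hyperelementary and $\psi$ is irreducible. We may assume that $\psi$ is not induced from a proper subgroup. A bar denotes the image in $\mathrm{GL}(\psi)$.

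By Clifford's theorem, every abelian normal subgroup of $\bar H$ acts isotypically, and is therefore cyclic. In particular, an $H$-lattice $M\subset\psi$ is a module over $\mathbb Z[\zeta_d]$, where $d=|\bar C|$, and $P$ acts on it semilinearly.

Let $P_0\subset P$ be the centraliser of $\bar C$. The group $P/P_0$ acts faithfully on $\mathbb Z_{(p)}[\zeta_d]$, which is unramified over $\mathbb Z_{(p)}$. So this ring contains an element of trace $1$ for this action. By Higman's criterion, and because $p\nmid[H:P]$, the module $M_{(p)}$ is a summand of $\mathrm{Ind}_{P_0}^HM_{(p)}$. Hence the $p$-exponent of $M$ divides that of its restriction to $P_0$.

*Case 1: $\bar P_0\neq1$.* Choose $z\in\bar P_0$ of order $p$ and central in $\bar P$. It is central in $\bar H$, so it has no non-zero fixed vector. Thus $M$ is killed by the norm of a lift of $z$ to $P$.

A subgroup of $\bar P_0$ that is normal in $\bar P$ is normal in $\bar H$. By the second result quoted above, $\bar P_0$ has a cyclic subgroup $A$ containing $z$, of index dividing $p^*/p$. As an $A$-module, $M_{(p)}$ is free over $\mathbb Z_{(p)}[\zeta_{|A|}]$, so its $p$-exponent divides $p$ by (1). By restriction and corestriction, the $p$-exponent over $P_0$ divides $p^*$. Hence $(\ast)$ applies to $\mathrm{Ind}_H^GM$.

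*Case 2: $\bar P_0=1$ and $P_0\ne P$.* Here $M$ has $p$-exponent $1$. Some $c\in[C,P]\subset N$ acts as a non-trivial root of unity of order prime to $p$, so $c-1$ is invertible on $M_{(p)}$. Lemma 3.2(1) applies to $\mathrm{Ind}_H^GM$.

*Case 3: $P$ acts trivially.* Choose a chain $1=Q_0\subset\dots\subset Q_s=P$ with successive indices $p$. Then $\mathrm{Ind}_C^G\psi-\mathrm{Ind}_H^G\psi$ is the sum of the classes of the lattices
$$\mathrm{Ind}_{CQ_i}^G\big(M\otimes\mathbb Z[\zeta_p]\big),$$
where $CQ_i$ acts on $\mathbb Z[\zeta_p]$ through $Q_i/Q_{i-1}$. Each of these satisfies $(\ast)$, and $\mathrm{Ind}_C^G\psi\in\Pi$. ∎

*Proof of Proposition 3.1.* Let $e$ be the index of $\Lambda+\Pi$. By Lemmas 3.3 and 3.4, the map $\rho\mapsto\rho^e$ is bijective on $\Omega$. Write $e\chi=\chi_1+\chi_2$ with $\chi_1\in\Lambda$ and $\chi_2\in\Pi$.

The generators of $\Pi$ are classes of rigid tori, and every torus embeds in a quasi-trivial one. This gives the first statement. If $\chi^N=0$, then $\chi_2^N=0$, and $\chi_2\in\Lambda$ by Lemma 3.2(2). ∎

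## 4. Cancellation of the auxiliary tori

The class of $T(K'/K)$ is a polynomial in $\mathbb L$ whose coefficients are combinations of étale algebras; compare [Rök11]. In this section we pass to a field over which these coefficients act as integers.

**4.1 Critical fields.** Let $\delta$ be a non-zero element of $K_0(\mathrm{Var}_k)$ or of $K_0(\mathrm{Var}_k)[1/p]$. We say that $k$ is *critical* for $\delta$ if $\delta$ vanishes over every non-trivial finite separable extension of $k$.

The Grothendieck ring commutes with filtered unions of fields. By Zorn's lemma, some separable algebraic extension of $k$ is therefore critical for the image of $\delta$.

**Lemma 4.1.** *Let $k$ be critical for $\delta$. Let $K'/K/k$ be finite separable field extensions, with $d=[K':K]$ and $m=[K:k]$. Then*
$$[T(K'/K)]\,\delta=\langle d\rangle_{\mathbb L^m}\,\delta .$$

*Proof.* Suppose that a variety $Z$ maps to the spectrum of a non-trivial finite separable extension of $k$. Then $[Z]\delta=0$ by the projection formula. Consequently, in a Galois-stable finite stratification over the separable closure, only the Galois-invariant strata contribute to a product with $\delta$.

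We apply this to $W=\mathrm{Res}_{K/k}\mathbb P_K(K')$, which is geometrically $(\mathbb P^{d-1})^m$, in two ways.

First stratify $W$ by the orbits of $T(K'/K)$. The Galois group permutes the $dm$ coordinates transitively, so the only invariant stratum is the open orbit $T(K'/K)$.

Next choose a $K$-basis of $K'$, and stratify $W$ by the products of cells $\mathbb A^{i_1}\times\dots\times\mathbb A^{i_m}$. The invariant strata are the $\mathrm{Res}_{K/k}\mathbb A^i=\mathbb A^{mi}$ for $0\le i<d$. ∎

**4.2 Arbitrary tori.** We need a splitting field in which the cyclic $p$-subgroups are small.

**Lemma 4.2.** *Let $p$ be invertible in $k$, and suppose that $\rho y\ne y$ for some $y\in H^1(k,T)$ and $\rho\in\Omega_p$. Then, for every $a\ge0$, the torus $T$ has a finite Galois splitting field whose group $G$ satisfies $p^a\mid[G:Z]$ for all cyclic $p$-subgroups $Z$.*

*Proof.* Let $\mathcal P$ be a Sylow $p$-subgroup of the absolute Galois group. If the conclusion fails, then the image of $\mathcal P$ in every sufficiently large finite quotient has a cyclic subgroup of index less than $p^a$. By compactness, $\mathcal P$ has an open procyclic subgroup.

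Let $l$ be the fixed field of $\mathcal P$, with $\sqrt{-1}$ adjoined if $p=2$. Its absolute Galois group is torsion-free by the Artin–Schreier theorem. A torsion-free pro-$p$ group has the same cohomological dimension as its open subgroups [Ser65], so $H^2(l,T[p])=0$.

Hence $H^1(l,T)$ is $p$-divisible. It is also killed by a power of $p$, so it is zero. By restriction and corestriction, the $p$-primary part of $y$ is zero if $p$ is odd, and is killed by $2$ if $p=2$. In both cases $\rho y=y$, a contradiction. ∎

**Proposition 4.3.** *If $p$ is invertible in $k$ and $\rho\in\Omega_p$, then $[T_y]-[T_{\rho y}]$ is killed by a power of $p$.*

*Proof.* We may assume that $\rho$ lies in one factor $\Omega$ of $\Omega_p$. Suppose that $\delta=[T_y]-[T_{\rho y}]$ is non-zero in $K_0(\mathrm{Var}_k)[1/p]$, and extend $k$ so that it is critical for $\delta$.

The polynomials $c\in\mathbb Z[1/p][x]$ with $c(\mathbb L)\delta=0$ form a proper ideal. They therefore have a common root $\lambda$ in a finite field of characteristic different from $p$. Choose $a$ such that $\lambda^{p^a}$ is zero or has order prime to $p$, and choose $G$ as in Lemma 4.2.

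Let $T_0$ be the largest subtorus of $T$ on whose lattice $N$ acts trivially. It is rigid because $p\nmid|G/N|$, and $\chi(T/T_0)^N=0$. By Propositions 3.1 and 2.5, there is an elementary torus $S$ with $[S]\delta=0$.

By Lemma 4.1, $[S]$ acts on $\delta$ as a product of factors $\langle d\rangle_{\mathbb L^m}$, where $d$ is a power of $p$ and $p^a\mid m$. None of these factors vanishes at $\lambda$. Indeed, if $\lambda^m=1$ its value is $d\neq0$, and otherwise $\lambda^{md}\ne1$. This is a contradiction. ∎

*Proof of Theorem A.* By §2.3, it is enough to treat $y'=\rho y$, where $p\mid n$ and $\rho$ lies in one factor of $\Omega_p$. Statement (1) follows from Proposition 3.1, Proposition 2.5 with $T_0=1$, and formula (3). Statement (2) follows from Proposition 4.3. ∎

**Remark 4.4.** Let $X$ be a toric variety containing $T$ as its open orbit. Applying Theorem A(2) to each orbit over its field of definition, we see that the twists of $X$ by $y$ and by $y'$ have the same class in $K_0(\mathrm{Var}_k)[1/n]$.

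## 5. Norm hypersurfaces

Throughout this section, $p$ is invertible in all fields considered and $\Omega=\Omega_p$. We remove the torsion first for the tori $T(E/k)$, and then use these as auxiliary subtori for the norm-one tori.

**5.1 Cyclotomic lattices.** The use of cyclotomic units in the next lemma goes back to the cyclic case of Amitsur's conjecture [Ami55], [Roq64].

Let $H'$ be a normal subgroup of index $p$ in $H$. A generator of $H/H'$, acting on the right, makes $M=I(H/H')$ a module over $\mathbb Z[\zeta]$, where $\zeta=\zeta_p$.

**Lemma 5.1.** *The torus $U$ of a $G$-lattice lying between $(1-\zeta)M$ and $M$ is rigid.*

*Proof.* Multiplication by $1-\zeta$ on $U$ factors through the torus of $M$. By (1), $\zeta$ acts trivially on the first cohomology of that torus. Thus $H^1(l,U)$ is killed by $(1-\zeta)^2$.

For $p=2$, it follows that $\Omega_p$ acts trivially. For $p$ odd, choose $c$ with $2c+r-1\equiv0\bmod p$. The unit $\zeta^c(1+\zeta+\dots+\zeta^{r-1})$ is congruent to $r$ modulo $(1-\zeta)^2$. So $\rho$ acts on $H^1(l,U)$ as an automorphism of $U$ does, and $U_u\simeq U_{\rho u}$. ∎

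**5.2 The tori $T(E/k)$.** Let $X_{\alpha,d}$ be the Severi–Brauer variety of dimension $d-1$ and class $\alpha$, where $d$ is a multiple of the index of $\alpha$. We write $X_\alpha$ when $d$ equals the index.

**Lemma 5.2.**

1. *We have $[X_{\alpha,md}]=\langle m\rangle_{\mathbb L^d}[X_{\alpha,d}]$.*
2. *If $\alpha$ and $\beta$ have coprime indices $a$ and $b$, then $[X_{\alpha+\beta}]=\Phi\,[X_\alpha][X_\beta]$, where $\Phi$ is the polynomial $\langle ab\rangle/(\langle a\rangle\langle b\rangle)$.*

*Proof.* The complement of the twisted linear subspace $X_{\alpha,md}$ in $X_{\alpha,(m+1)d}$ is a vector bundle of rank $md$ over $X_{\alpha,d}$. This gives the first statement by induction on $m$.

For the second, apply Lemma 2.1 to the two projections of $X_\alpha\times X_{\alpha+\beta}$. We obtain $\langle a\rangle[X_{\alpha+\beta}]=\langle a\rangle_{\mathbb L^b}[X_\alpha][X_\beta]$. So $[X_{\alpha+\beta}]-\Phi[X_\alpha][X_\beta]$ is killed by $\langle a\rangle$, and by symmetry it is killed by $\langle b\rangle$. These two polynomials generate the unit ideal, by Euclid's algorithm. ∎

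Let $E$ be an étale algebra of degree $d$ that splits $\alpha$. With the appropriate sign in (1), $X_{\alpha,d}$ is the twist of $\mathbb P(E)$ by the torsor $T(E/k)_\alpha$. Its decomposition into orbits gives
$$[X_{\alpha,d}]=[T(E/k)_\alpha]+\sum_i[T(E_i/l_i)_\alpha]. \tag{4}$$
Here $l_i/k$ is finite separable, $E_i$ is a proper factor of $E\otimes l_i$, and the $i$-th term is a torsor over $l_i$ viewed as a $k$-variety.**Proposition 5.3.** *The torus $T(E/k)$ is weakly rigid for every non-zero étale algebra $E$.*

*Proof.* We argue by induction on $d$, over all fields at once. Suppose that $\delta=[T(E/k)_\alpha]-[T(E/k)_{\rho\alpha}]$ is non-zero, and make $k$ critical for $\delta$. By (4) and the induction hypothesis,
$$\delta=[X_{\alpha,d}]-[X_{\rho\alpha,d}].$$
Every central simple algebra has a maximal étale subalgebra, so the corresponding differences vanish in degrees less than $d$. By Lemma 5.2, the index of $\alpha$ must equal $d$ and be a prime power. It is a power of $p$ because $\rho\alpha\neq\alpha$. In particular, $E$ is a field.

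The two projections of $X_{\alpha,d}\times X_{\rho\alpha,d}$ show that $\langle d\rangle\delta=0$, so $\mathbb L^d\delta=\delta$. By Proposition 4.3, $p^j\delta=0$ for some $j$. The ring $\mathbb Z[x]/(p^j,x^d-1)$ is local, with maximal ideal $(p,x-1)$. By Lemma 4.1, it therefore suffices to show that $[S]\delta=0$ for some product $S$ of tori $T(K'/K)$ with $p\nmid[K':K]$.

Let $F$ be the Galois closure of $E=F^{H_0}$, with group $G$.

Suppose first that $G$ is a $p$-group. Then $E$ is cyclic of degree $p$ over a subfield $E_1$. The torus $T(E/k)$ is the almost direct product of $T(E_1/k)$ and of the image of the kernel of $N_{E/E_1}$. The first is weakly rigid by induction. The lattice of the second is the image of $I(G/H_0)$ in the lattice $M$ of that kernel, and this image contains $(1-\zeta)M$. So the second is rigid by Lemma 5.1. Lemma 2.4(1) now gives $\delta=0$, a contradiction.

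Hence the subgroup $N'$ generated by the elements of order prime to $p$ is non-trivial, and $H_1=H_0N'$ strictly contains $H_0$. By induction, $T_0=T(F^{H_1}/k)$ is weakly rigid.

Choose Sylow $p$-subgroups $Q\subset P$ of $H_0\subset H_1$, and a chain $Q=Q_0\subset\dots\subset Q_s=P$ with successive indices $p$. Set $M_i=I(Q_i/Q_{i-1})$. Computing the class of $I(H_1/Q)$ in two ways gives
$$\chi\big(T(E/k)/T_0\big)=[I(H_1/P)]-[I(H_0/Q)]+\sum_i[M_i]. \tag{5}$$

The group $Q$ surjects onto the $p$-group $H_1/N'$, so $Q_i=Q(Q_i\cap N')$. Thus some element of $Q_i\cap N'$ maps to our chosen generator of $Q_i/Q_{i-1}$. Since $N'$ is normal, it follows that
$$(1-\zeta)M_i\subset I_{N'}M_i\subset M_i .$$
The torus of $I_{N'}M_i$ is therefore rigid, by Lemma 5.1. By (2), it embeds in a product of tori $T(F/F^{\langle h\rangle})$ with $h$ of order prime to $p$.

For the first two terms of (5), we use the neutral pairs $S\subset S$; the corresponding relative degrees are also prime to $p$. Proposition 2.5 now provides the required product $S$. ∎

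**5.3 The norm-one tori.** We recall that Weil restriction respects equality in the Grothendieck ring.

**Lemma 5.4.** *Let $K$ be an étale $k$-algebra. If two affine $K$-varieties $Z$ and $Z'$ have the same class over $K$, then $[\mathrm{Res}_{K/k}Z]=[\mathrm{Res}_{K/k}Z']$. In particular, Weil restriction preserves weak rigidity.*

*Proof.* There is an affine $W$ with $Z\sqcup W\approx Z'\sqcup W$. The functor $\mathrm{Res}_{K/k}$ preserves surjective monomorphisms, and hence the relation $\approx$.

The variety $\mathrm{Res}_{K/k}(Z\sqcup W)$ is the disjoint union of $\mathrm{Res}_{K/k}Z$ and of varieties $\mathrm{Res}_{K'/l}Z\times_l\mathrm{Res}_{K''/l}W$, where $K\otimes l=K'\times K''$ and $K''\ne0$. By induction on the degree, the classes of the latter varieties do not change when $Z$ is replaced by $Z'$. ∎

*Proof of Theorem B.* The two hypersurfaces are torsors under the kernel $T$ of $N_{E/k}$, and $H^1(k,T)=k^*/N_{E/k}(E^*)$. By §2.3, it is enough to show that $T$ is weakly rigid for $\Omega_p$ whenever $p$ is invertible in $k$.

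We argue by induction on $d=[E:k]$. Suppose that $\delta=[T_y]-[T_{\rho y}]\ne0$, and make $k$ critical for $\delta$. Then $p\mid d$.

If $E$ is not a field, $T$ is the almost direct product of a split torus and of the norm-one tori of the factors of $E$. If $E$ has a proper intermediate field $E_1$, then $T$ is the almost direct product of the kernels of $N_{E_1/k}$ and $N_{E/E_1}$. Both cases are excluded by induction and Lemmas 2.4 and 5.4.

Therefore $E=F^{H_0}$, where $F$ is the Galois closure and $H_0$ is a maximal subgroup of $G$. If $G$ were a $p$-group, $E$ would be cyclic of degree $p$, which Lemma 5.1 excludes. Since $H_0$ is maximal and has index divisible by $p$, it is not a $p$-group either. Choose $h\in H_0$ of prime order $q\ne p$.

The action of $G$ on $G/H_0$ is faithful and primitive, so the normal closure $N'$ of $h$ is transitive. Thus $I(G/H_0)=I_{N'}\mathbb Z[G/H_0]$. By (2), $T(E/k)$ embeds in $S=T(F/F^{\langle h\rangle})^t$ for some $t$. This pair is weakly neutral by Proposition 5.3.

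Now $T$ is isogenous to $T(E/k)$. Example 2.6 and Lemma 4.1 give $\langle d\rangle\delta=0$, so $\mathbb L^d\delta=\delta$. Proposition 2.5 gives $[S]\delta=0$. Since $d$ divides $[G:\langle h\rangle]$, Lemma 4.1 turns this into $q^t\delta=0$. Together with Proposition 4.3, this yields $\delta=0$. ∎

**Remark 5.5.** These proofs use the permutation structure of the two lattices. We do not know whether the difference in Theorem A(2) can be non-zero, even for a torus split by a $p$-extension.

## 6. Products of Severi–Brauer varieties

Let $\alpha$ and $\alpha'$ generate the same subgroup of $\mathrm{Br}(k)$, of order invertible in $k$. Applying Proposition 5.3 and §2.3 to each term of (4), we obtain
$$[X_{\alpha,d}]=[X_{\alpha',d}]. \tag{6}$$
We pass to products by exchanging generators, as is done for conics and surfaces in [Kol05] and [Hog09].

*Proof of Theorem C.* For a product $Z$ of Severi–Brauer varieties of dimensions $d_i-1$, set $P_Z=\prod\langle d_i\rangle_x$. We say that $Z$ *reduces to* another such product $Z'$ if $c=P_Z/P_{Z'}$ is a polynomial and $[Z]=c(\mathbb L)[Z']$. This relation is transitive and compatible with products.

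It is enough to show that all products generating a given subgroup $B\subset\mathrm{Br}(k)$ reduce to a single one. By Lemma 5.2, we may assume that $B$ is a $p$-group and that the product is $\prod_jX_{\beta_j}$.

Choose $\gamma_1,\dots,\gamma_m\in B$ forming a basis of $B/pB$, as follows: $\gamma_i$ has minimal index among the elements that are independent of $\gamma_1,\dots,\gamma_{i-1}$ modulo $pB$. We show that $\prod X_{\beta_j}$ reduces to $\prod X_{\gamma_i}$.

Let $Z_j$ denote the product of the factors other than the $j$-th. If $\beta_j$ lies in the subgroup generated by the other classes, then it vanishes at every point of $Z_j$, and the product reduces to $Z_j$ by Lemma 2.1. We may thus assume that the $\beta_j$ form a basis of $B/pB$.

Suppose that $\beta_j=\gamma_j$ for $j<i$, and write $\gamma_i=\sum c_j\beta_j$. Some $c_j$ with $j\ge i$ is prime to $p$; after renumbering, we may assume that $j=i$. By minimality, the index of $\gamma_i$ divides that of $\beta_i$.

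Over the residue field of any point of $Z_i$, the classes $\beta_i$ and $\gamma_i$ generate the same subgroup. By (6), Lemma 5.2(1) and Lemma 2.1, the product $Z_i\times X_{\beta_i}$ reduces to $Z_i\times X_{\gamma_i}$. We conclude by induction on $i$. ∎

**Remark 6.1.** In characteristic zero, the converse follows from known results. Extension of scalars to $\bar k$ shows that the class of a product determines the dimensions of its factors of positive dimension. The class also determines the stable birational type ([LL03]; see [Kol05] for non-closed fields). It therefore determines the subgroup of $\mathrm{Br}(k)$ split by the function field, which is the subgroup generated by the factors [Ami55].
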